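# Compressions of hyperbolic group factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The II$_1$ factor of a torsion-free hyperbolic group is shown to have trivial fundamental group whenever some infinite, finitely generated subgroup has no first cohomology with tempered coefficients. Neither property (T) nor an ambient Lie group is needed. The result covers random groups at every density $0<d<1/5$ and fundamental groups of compact negatively curved Kähler manifolds of complex dimension at least two. It follows from a compactness theorem for representations in hyperbolic group factors, whose proof rests on the fact that rescaled word length converges to a Dirichlet form.

## Introduction.

A II$_1$ factor $\mathcal P$ belongs to a one parameter family $(\mathcal P_t)_{t>0}$, whose members with $t<1$ are its compressions by projections of trace $t$. The fundamental group $\mathcal F(\mathcal P)$ of Murray and von Neumann [15] records which members are isomorphic to $\mathcal P$. Connes [5] showed that it is countable for the factor of an i.c.c. group with property (T). Popa [23] found the first case in which it is trivial, namely $L(\mathbb Z^2\rtimes SL_2(\mathbb Z))$. Property (T) factors with trivial [3] and with nontrivial [28] fundamental group are now known. The groups in [3] and [23] are far from hyperbolic.

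Free probability provides computations of the opposite kind. Voiculescu [29], Dykema [9] and Rădulescu [24] identified the compressions of the free group factors. Dykema and Rădulescu [10] showed that the phenomenon belongs to free products in general: for II$_1$ factors $A_1,\dots,A_k$ with $k\ge2$, and for small $t$,
$$(A_1*\cdots*A_k)_t\cong(A_1)_t*\cdots*(A_k)_t*L(F_{(k-1)(t^{-2}-1)}).\tag1$$
The free group factors have recently been shown to be mutually isomorphic [18], so that $\mathcal F(L(F_2))=\mathbb R_+^*$. By [27] the same holds for closed orientable surface groups of genus at least two. It is natural to ask whether this self-similarity comes from negative curvature alone.

In this paper we show that it requires cohomology. Call a unitary representation *tempered* if it is weakly contained in the regular representation $\lambda$. Consider the following condition on an infinite, finitely generated group $\Sigma$:
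$$H^1(\Sigma,\sigma)=0\quad\text{for every tempered representation }\sigma.\tag2$$
We prove that *if a torsion-free hyperbolic group $\Gamma$ has a subgroup satisfying (2), then $\mathcal F(L(\Gamma))=\{1\}$.*

Condition (2) is much weaker than property (T). It holds for the fundamental group of a closed manifold if zero is not in the spectrum of the Laplacian on $L^2$ one-forms of the noncompact universal cover. Indeed, the cellular Laplacian in degree one is then invertible over $C_r^*(\Sigma)$; see [14, Chapter 2]. This applies to real hyperbolic manifolds of dimension at least four [8] and to negatively curved Kähler manifolds of complex dimension at least two [11]. We also verify (2) for random groups at densities $0<d<1/5$. For $d<1/6$ these groups have the Haagerup property [17], so the argument used in [10] to distinguish factors from $L(F_\infty)$ does not apply to them.

The result comes from a compactness theorem, in the spirit of Bestvina [2] and Paulin [20]. Let $\Lambda$ be an i.c.c. hyperbolic group and let $M=L(\Lambda)\bar\otimes B(\ell^2)$. Write $x_h\in B(\ell^2)$ for the Fourier coefficients of $x\in M$. Let $p\in M$ be a nonzero finite projection. Call a homomorphism $\pi:\Sigma\to\mathcal U(pMp)$ *admissible* if $\pi$ is tempered and $\operatorname{Ad}\pi$ is tempered on $L^2(pMp)\ominus\mathbb Cp$. Its *conjugates* are the homomorphisms $V^*\pi(\cdot)V$, where $V\in M$ and $VV^*=p$.

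Suppose that $\Sigma$ satisfies (2) and embeds in some hyperbolic group. Let $F$ be a finite symmetric generating set containing the identity. We show that for every $\varepsilon>0$ there is a single $L$ such that every admissible $\pi$ has a conjugate satisfying
$$\sum_{s\in F}\sum_{|h|>L}\|\pi(s)_h\|_{HS}^2\le\varepsilon^2\operatorname{Tr}(p).\tag3$$
This bounds $\operatorname{Tr}(p)$ from below.

In §1 we prove that word length, after rescaling, becomes a Dirichlet form on an ultraproduct of copies of $M$. This replaces the $\mathbb R$-tree of Bestvina and Paulin. The key step, Lemma 1.1, was suggested by the duplicity theorem of Hebisch, Kuhn and Steger [13] for free groups. In §2 we dilate the resulting semigroup, using the moment recursion of Dabrowski [6] and the approximation by inner derivations credited there to Junge, Ricard and Shlyakhtenko. In §3 we prove (3), working in the framework of Popa's deformation/rigidity theory; compare Peterson's use of coarse bimodules in [21], [22]. Random groups are treated in §4.

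## §1. Word length as a Dirichlet form.

Throughout §§1–3, $\Lambda$ and $M$ are as above. We use the right-invariant metric $d(a,c)=|ac^{-1}|$ and its Gromov compactification $\bar\Lambda$. We regard $M$ as the commutant of the right translations on $\mathcal H=\ell^2(\Lambda)\otimes\ell^2$. Thus $x\in M$ has kernel $x(a,c)=x_{ac^{-1}}$, and $\|x\|_2^2=\sum_h\|x_h\|_{HS}^2$. Functions on $\Lambda$ act on $\mathcal H$ by multiplication, and $Q_R$ denotes the indicator function of the ball of radius $R$. The letter $C$ denotes constants that may vary from line to line.

Call continuous functions $f,f':\bar\Lambda\to[0,1]$ *disjoint* if their supports are disjoint. Geodesics joining these supports then pass within a bounded distance of the identity $e$. The pairs $(a,c)$ with $ac^{-1}=h$ are the pairs $(ho^{-1},o^{-1})$, and only points $o$ near a geodesic $[h,e]$ contribute to $fxf'$. Hence
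$$\|fxf'\|_{HS}^2\le C\sum_h(1+|h|)\|x_h\|_{HS}^2,\qquad\|Q_Rfxf'\|_{HS}^2\le C(1+R)\|x\|_2^2.\tag4$$
By compactness we can fix finitely many triples $(f_j,q_j,f_j')$, with $f_j$ disjoint from $1-q_j$ and $q_j$ disjoint from $f_j'$, such that
$$\sum_jf_j(a)f_j'(c)\ge1\quad\text{whenever $a\ne c$ and $e$ lies on a geodesic from $a$ to $c$.}\tag5$$
We take this family to be invariant under $(f,q,f')\mapsto(f',1-q,f)$.

Limits in $n$ are taken along a fixed free ultrafilter $\omega$. Given semifinite algebras $(P_n,\tau_n)$, call a sequence $x_n\in P_n$

- *finite* if it is bounded both in norm and in $L^2$;
- *flat* if it is finite and $\|x_n\|\to0$;
- *tight* if it is finite and orthogonal to every flat sequence in the ultraproduct of the spaces $L^2(P_n)$.

Cutting $|x_n|$ at a level that tends slowly to zero splits a finite sequence into a flat part and a tight part. The tight sequences form a $*$-ideal among the bounded sequences. Modulo null vectors they form a Hilbert algebra, whose von Neumann algebra we call the *tracial ultraproduct*. Every bounded sequence defines an element of it by multiplication. For a finite sequence, this element is its tight part.

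Fix numbers $t_n>0$ and $1\le L_n\to\infty$. Let $(\mathcal N,\tau)$ be the tracial ultraproduct of the algebras $(M,\operatorname{Tr}/t_n)$; it is a factor. Let $D_n$ be the Fourier multiplier $h\mapsto|h|/L_n$.

Ozawa [19, Theorem 1] proved that for $|z|<1$ the Schur multiplier $z^{d(a,c)}$ has completely bounded norm at most $C|1-z|/(1-|z|)$. Every $m\in C_c^\infty(\mathbb R)$ is an integral of the functions $u\mapsto e^{-(1+i\xi)u}$ against a Schwartz function of $\xi$. Therefore $m(D_n/r)$ is completely bounded, uniformly in $n$ and $r\ge1$. Such multipliers preserve flat sequences, and hence tight ones. Fix $0\le m\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\Pi_r=(m(D_n/r))_n$.

Let $\mathcal A_r$ consist of the tight sequences for which $x_n$ is supported in the ball of radius $rL_n$. It is a Banach space for the norm $\sup_n(\|x_n\|+t_n^{-1/2}\|x_n\|_2)$, and $D=(D_n)$ is bounded on it. Let $\mathcal A=\bigcup_r\mathcal A_r$, and let $\mathcal M$ be the weak closure of its image in $\mathcal N$. Here and below, subalgebras need not contain the unit. The operator $D$ is positive and essentially self-adjoint on $\mathcal A\subset L^2(\mathcal M)$, and $E_{\mathcal M}=\lim_r\Pi_r$ on $L^2(\mathcal N)$. For $z_i,b_i\in\mathcal A$ we write
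$$\Big\|\sum z_i\otimes b_i\Big\|_\omega=\lim_n\Big\|\sum z_{i,n}\otimes b_{i,n}^{\rm op}\Big\|_{\min}.$$

We also need the tracial ultraproduct of the algebras $(B(\mathcal H),\operatorname{Tr}/t_nL_n)$. Let $\mathcal B$ be its corner orthogonal to all finitely supported functions on $\Lambda$. Since $L_n\to\infty$, the elements of $\mathcal A$ lie in this corner.

Let $\Psi$ consist of those $x\in\mathcal B$ that commute with the right translations and satisfy $fxf'\in L^2(\mathcal B)$ for all disjoint $f,f'$. It is a $*$-algebra, because $fxyf'=fx(qyf')+(fx(1-q))yf'$ for any $q$. By (4) it contains the image of $\mathcal A$. Let $\Psi_0\subset\Psi$ consist of the elements that commute with $C(\bar\Lambda)$. Equivalently, $fxf'=0$ for all disjoint $f,f'$.

**Lemma 1.1.** *There is a $*$-preserving, $\Psi_0$-bimodular projection $T:\Psi\to\Psi_0$ whose kernel $\Psi_1$ satisfies $\Psi_1\Psi_1\subset\Psi_0$. It is a finite sum of maps $c\,\Theta(\cdot)$, where $c\in C(\bar\Lambda)''$ and $\Theta$ is a pointwise weak$^*$ limit of Schur multipliers with uniformly bounded completely bounded norms.*

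*Proof.* For $\alpha=(o,j)$ put $f_\alpha(a)=f_j(ao^{-1})$, and define $q_\alpha$ and $f'_\alpha$ in the same way. Set
$$\Theta_R(z)=\frac1R\sum_{R<|o|\le2R}f'_\alpha(e)\,f_\alpha zq_\alpha,\qquad\Theta_R'(z)=\frac1R\sum_{R<|o|\le2R}f_\alpha(e)\,(1-q_\alpha)zf'_\alpha.\tag6$$
Choose a closed neighborhood of $\operatorname{supp}f_j'$ that misses $\operatorname{supp}q_j$, and call $\alpha$ *outward* if $o^{-1}$ lies in it. Only outward $\alpha$ contribute to $\Theta_R$. For outward $\alpha$, geodesics from $e$ to $\operatorname{supp}q_\alpha$ pass near $o$. These supports therefore have bounded multiplicity on each sphere $|o|=k$, and they shrink uniformly to $o$ in $\bar\Lambda$ as $k\to\infty$.

It follows that $\|\Theta_R\|_{cb}\le C$, and that $\Theta_R(z)$ asymptotically commutes with $C(\bar\Lambda)$ as $R\to\infty$. It also follows that replacing the base point $e$ by another point changes $\Theta_R$ by $o(1)$. By (5), $\Theta_R(1)\ge1$ in $\mathcal B$. The same statements hold for $\Theta_R'$.

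Let $(\Theta,\Theta')$ be a pointwise weak$^*$ cluster point of the Cesàro means of $(\Theta_R,\Theta'_R)$ over $R=2^i$. Both maps send $\Psi$ into $\Psi_0$ and are $\Psi_0$-bimodular. The elements $\Theta(1)$ and $\Theta'(1)$ are invertible in $C(\bar\Lambda)''$.

Fix disjoint $f,f'$, and disjoint closed neighborhoods $V^-,V^+$ of their respective supports. Let $u=(u_j)$ be Hilbert–Schmidt operators on $\mathcal H$, with the kernel of $u_j$ supported in $\operatorname{supp}f_j\times\operatorname{supp}f_j'$. Let $u_\alpha$ be the translate of $u_j$ by $o$, and put
$$A_R^\pm u=\frac1R\sum_{o\in V^\pm,\ R<|o|\le2R}fu_\alpha f'.$$
We claim that
$$\sum_{R=2^i}\|A_R^+u-A_R^-u\|_{HS}^2\le C\sum_j\|u_j\|_{HS}^2.\tag7$$

To see this, put $U_h(k)=\sum_{d(h,o)=k}u_\alpha(h,e)$. Boundedly many terms of this sum are nonzero, so $\sum_{h,k}\|U_h(k)\|_{HS}^2\le C\sum_j\|u_j\|_{HS}^2$. Suppose that $f(a)u_\alpha(a,c)f'(c)\ne0$ and that $|o|$ is large. Both $e$ and $o$ are then near $[a,c]$. Hence $o\in V^\pm$ for one choice of sign, and $d(a,o)=|a|\pm|o|+O(1)$.

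Let $\kappa_R$ be the difference of the uniform probability measures on the integers of $[-2R,-R)$ and of $(R,2R]$. With $h=ac^{-1}$, the $(a,c)$ entry of $A_R^+u-A_R^-u$ equals $f(a)f'(c)(U_h*\kappa_R)(|a|)$, up to $R^{-1}$ times boundedly many terms from the ends of these intervals. The pair $(h,|a|)$ determines $(a,c)$ up to boundedly many choices. Since $|\hat\kappa_R(\theta)|\le C\min(R|\theta|,(R|\theta|)^{-1})$, Plancherel's theorem gives (7). Each $A_R^\pm$ is a finite sum, so (7) also holds in $L^2(\mathcal B)$.

Now let $x,y\in\Psi$, and take $u_j=f_jxq_jyf_j'$ and $u_j'=f_jx(1-q_j)yf_j'$. As $o\in V^-$ tends to infinity, the oscillation of $f'_\alpha$ on $\operatorname{supp}f'\cup\{e\}$ tends to zero. For large $R$, therefore, only outward $\alpha$ occur in $A_R^-u$. For these we have $q_\alpha=q_\alpha\tilde f$, where $\tilde f$ is a fixed function that equals $1$ near $V^-$ and is disjoint from $f'$. Using bounded multiplicity and $\tilde fyf'\in L^2(\mathcal B)$, we may replace $f_\alpha'$ by the constant $f_\alpha'(e)$. Thus, in $L^2(\mathcal B)$,
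$$A_R^-u=\Theta_R(x)\,fyf'+o(1).$$
In the same way,
$$A_R^+u'=fxf'\,\Theta_R'(y)+o(1),\qquad A_R^+(u+u')=fxyf'\,\Theta_R'(1)+o(1).$$
Taking Cesàro means and using (7), we obtain
$$fxyf'\,\Theta'(1)=\Theta(x)\,fyf'+fxf'\,\Theta'(y).$$
For $x=1$ this reads $fyf'\,\Theta'(1)=\Theta(1)\,fyf'$. Hence the bimodular projections $T^l=\Theta(1)^{-1}\Theta$ and $T^r=\Theta'(1)^{-1}\Theta'$ satisfy
$$xy-T^l(x)y-xT^r(y)\in\Psi_0\qquad(x,y\in\Psi).\tag8$$

It remains to symmetrize. Condition (8) is affine in the pair $(T^l,T^r)$, and it is equivalent to $\ker T^l\cdot\ker T^r\subset\Psi_0$. Averaging (8) with its adjoint, we may assume that $T^r(x)=T^l(x^*)^*$.

Let $v\in\ker T^l$ and $w\in\ker T^r$. Write $wv=c+v'$ with $c\in\Psi_0$ and $v'\in\ker T^l$. Then $v'v'^*\in\Psi_0$, while also $v'v'^*=w(vv'^*)-cv'^*\in\ker T^r$. Hence $v'=0$. Thus $(T^r,T^l)$ satisfies (8) as well, and $T=\frac12(T^l+T^r)$ is as required. ∎

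Let $\mathcal K$ be the Hilbert space spanned by the finite sequences in $(B(\mathcal H),\operatorname{Tr}/t_nL_n)$.

**Lemma 1.2.** *The von Neumann algebra generated on $\mathcal K$ by left and right multiplication by $C(\bar\Lambda)$ contains a positive operator $\Xi$, commuting with the adjoint operation, such that $H(x)=(\Xi^{1/2}(f_jxf_j'))_j$ satisfies $\|H(x)\|^2=\langle Dx,x\rangle$ for all $x\in\mathcal A$.*

*Proof.* Put $w(a,c)=\sum_jf_j(a)^2f_j'(c)^2$, and choose geodesics $[a,c]$ equivariantly. For $a\ne c$ and large $R$ set
$$N(v)=\sum_{d(o,v)\le R}w(ao^{-1},co^{-1}),\qquad F_R(a,c)=\sum_{v\in[a,c],\ |v|\le R}N(v)^{-1}.$$
Interchanging the sums gives $\sum_o(wF_R)(ao^{-1},co^{-1})=d(a,c)+1$.

Consider pairs with $w(a,c)>0$ and $|a|,|c|\ge3R$. For these, $N(v)$ is comparable to $R$ by (5), so $F_R\le C$. Passing to a sufficiently close pair in $\bar\Lambda^2$ moves the points $v$ by a bounded distance. It therefore changes $N(v)$ by $O(1)$ and $F_R$ by $O(1/R)$. On these pairs, $F_R$ is thus within $O(1/R)$ of a continuous function $\tilde F_R:\bar\Lambda^2\to[0,C]$. Consequently
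$$\sum_o(w\tilde F_R)(ho^{-1},o^{-1})=|h|\,(1+O(1/R))+O_R(1).$$
Since $w$ is symmetric, we may take $\tilde F_R$ to be symmetric. Let $\Xi$ be a weak cluster point of the Schur multiplications by $\tilde F_R$ on $\mathcal K$. ∎

For $x,y\in\mathcal A$ and $z\in\mathcal A+\mathbb C1$, put
$$G(y,z,x)=D(yz)x+yD(zx)-D(yzx)-yD(z)x.\tag9$$

**Theorem 1.3.** *There is a derivation $\delta$ of $\mathcal A$ into a Hilbert $\mathcal A$-bimodule with the following properties.*

(i) *$\|\delta(x)\|^2=\langle Dx,x\rangle$ and $2\langle z\delta(x)b,\delta(y)\rangle=\tau(G(y^*,z,x)b)$, for $x,y,b\in\mathcal A$ and $z\in\mathcal A+\mathbb C1$.*

(ii) *For $y\in\mathcal A_r$, the positive functional $z\otimes b\mapsto\langle z\delta(y)b,\delta(y)\rangle$ on $\mathcal A\odot\mathcal A^{\rm op}$ is dominated by a functional $\beta_y$ satisfying*
$$|\beta_y(z\otimes b)|\le C_y\|z\|_2\|b\|_2,\qquad\Big|\beta_y\Big(\sum z_i\otimes b_i\Big)\Big|\le C_y\Big\|\sum\Pi_{2r+2}(z_i)\otimes b_i\Big\|_\omega.$$

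*Moreover, $e^{-sD}$ is a completely positive contraction of $\mathcal M$ for every $s\ge0$.*

*Proof.* Write $H=H_0\oplus H_1$ for the flat and tight components. A finite sequence annihilates flat vectors. On these vectors $\mathcal A$ therefore commutes with $C(\bar\Lambda)$, on either side. The identity $f_jxyf_j'=f_jx(q_jyf_j')+(f_jx(1-q_j))yf_j'$ now shows that $H_0$ is a derivation.

The formula for $H_1$ makes sense on all of $\Psi$. There it is $\Psi_0$-bimodular, vanishes on $\Psi_0$, and satisfies $\|H_1(x^*)\|=\|H_1(x)\|$. By Lemma 1.1, $\vartheta=2T-\mathrm{id}$ is a bounded $*$-automorphism of $\Psi$, so $T$ is a conditional expectation. On the ideal $\mathcal J=\Psi_1+\Psi_1\Psi_1$ define
$$\langle zu,z'u'\rangle=\langle T(z'^*z)H_1(u),H_1(u')\rangle=\langle H_1(z'^*zu),H_1(u')\rangle\qquad(z,z'\in\Psi,\ u,u'\in\Psi_1).$$
The first expression shows that this form is positive and that left multiplication by $\Psi$ is a bounded $*$-representation. The second shows that the form is well defined.

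The adjoint operation is isometric on $\Psi_1$. It is isometric on $\Psi_1\Psi_1$ because
$$\langle u_3u_4,u_1u_2\rangle=\langle u_1^*(u_3u_4),u_2\rangle=\langle u_1^*,u_2u_4^*u_3^*\rangle=\langle u_2^*u_1^*,u_4^*u_3^*\rangle.$$
Hence right multiplication is also a bounded $*$-representation.

Give the completion of $\mathcal J$ the bimodule structure $z\cdot\xi\cdot b=z\xi\vartheta(b)$. Then $\delta_1(x)=\frac12(x-\vartheta(x))$ is a derivation, and $\|\delta_1(x)\|=\|H_1(x)\|$. Put $\delta=H_0\oplus\delta_1$.

There is an antiunitary that exchanges the two actions and sends $\delta(x)$ to $\delta(x^*)$. On the first summand it is the adjoint operation followed by a permutation of the indices $j$. On the second it is $\xi\mapsto-\vartheta(\xi)^*$. Now (i) follows from Lemma 1.2 and the Leibniz rule, as in [4].

For (ii), set
$$\beta_y(z\otimes b)=\langle zH_0(y)b,H_0(y)\rangle+2\langle T(z)H_1(y)T(b),H_1(y)\rangle.$$
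This exceeds the given functional by $\langle z\delta_1(y)b,\delta_1(y)\rangle$, computed with the untwisted multiplication of $\mathcal J$, which is a positive functional.

By (i), $\beta_y(1\otimes bb^*)\le2\|\delta(y)b\|^2\le C_y\|b\|_2^2$, and similarly on the left. The Cauchy–Schwarz inequality gives the first bound. Since $H(y)=Q_{(r+1)L_n}H(y)$, the description of $T$ in Lemma 1.1 shows that $\beta_y(z\otimes b)=\beta_y(\Pi_{2r+2}(z)\otimes b)$. The same description gives the second bound, because left and right multiplication on Hilbert–Schmidt operators is the spatial tensor product representation.

Finally, let $x=x^*\in\mathcal A$ and let $P$ be a real polynomial with $P(0)=0$. The vector $\delta(P(x))$ is obtained by applying to $\delta(x)$ the divided difference of $P$, evaluated at left and right multiplication by $x$. Hence $\|\delta(P(x))\|\le\sup|P'|\,\|\delta(x)\|$, the supremum being over a compact interval containing the spectra of the $x_n$. By lower semicontinuity, the closed form of $D$ decreases under every real $1$-Lipschitz function that vanishes at $0$. The same holds for matrices over $\mathcal M$, since matrix indices can be absorbed into $B(\ell^2)$. The last assertion now follows from the noncommutative Beurling–Deny criterion [7]. ∎

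By (i), the vectors $\delta(y)$ are left and right bounded. The closure $\mathcal K_\delta$ of $\mathcal A\delta(\mathcal A)\mathcal A$ is therefore a normal $\mathcal M$-bimodule. From now on $\delta(y)$ stands for its projection onto $\mathcal K_\delta$.

## §2. Two dilations.

Let $\pi_n:\Sigma\to\mathcal U(p_nMp_n)$ be admissible, and take $t_n=\operatorname{Tr}(p_n)$ in §1. We obtain a homomorphism $\pi:\Sigma\to\mathcal U(p\mathcal Np)$ with $\tau(p)=1$. The representation $\operatorname{Ad}\pi$ on $L^2(p\mathcal Np)\ominus\mathbb Cp$ is tempered, being contained in an ultraproduct of tempered representations.

For a finitely supported family of operators $b=(b_g)_{g\in\Sigma}$, put $\|b\|_\Sigma=\|\sum_g\|b_g\|\lambda(g)\|$. This norm is submultiplicative for convolution. Call a bimodule *tame* if
$$\Big\|\sum_g\pi(g)\xi b_g\Big\|\le\|b\|_\Sigma\|\xi\|\tag{10}$$
for all vectors $\xi$ and all families $b$ in the algebra acting on the right.

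To prove tameness it suffices to show that $|\sum_g\langle\pi(g)\xi b_g,\xi\rangle|\le C_\xi\|b\|_\Sigma$ for $\xi$ in a total set. Indeed, if $X$ is the operator in (10), this bound applied to the powers of $X^*X$ confines the spectral measure of $X^*X$ at $\xi$ to $[0,\|b\|_\Sigma^2]$. The criterion also shows that tameness is preserved under tensoring on the right by any bimodule.

Since $\pi_n$ is tempered, completely bounded maps $\Phi_n:M\to M$ satisfy
$$\Big\|\sum_g\Phi_n(\pi_n(g))\otimes b_g^{\rm op}\Big\|_{\min}\le\|\Phi_n\|_{cb}\|b\|_\Sigma.\tag{11}$$
In applying (11), we use that every $b\in\mathcal M$ is a strong limit of elements of $\mathcal A$ whose terms have norm at most $C\|b\|$. These are obtained by applying $\Pi_r$ to tight approximants of $b$.

**Definition 2.1.** Let $N\subset\mathcal N$ be a von Neumann subalgebra that contains $\pi(\Sigma)$ and on which $\tau$ is semifinite. Let $\phi$ be a positive contraction on $L^2(N)$. A *tame dilation* of $\phi$ is a semifinite algebra $P\supset N$, with trace extending $\tau$, together with a trace-preserving involutive automorphism $\iota$ of $P$. We require that $E_N\circ\iota=\phi$ on $L^2(N)$ and that the $N$-bimodule $L^2(P)\ominus L^2(N)$ be tame.

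**Lemma 2.2.** *Suppose that $p\le1_{\mathcal M}$, and let $N=1_{\mathcal M}\mathcal N1_{\mathcal M}$. Then $E_{\mathcal M}$, acting on $L^2(N)$, has a tame dilation.*

*Proof.* We first prove an estimate of Akemann–Ostrand type [1]. For $y\in L^2(N)\ominus L^2(\mathcal M)$ and $z_i,b_i\in\mathcal A$,
$$\Big\|\sum z_iyb_i\Big\|_2\le C\Big\|\sum z_i\otimes b_i\Big\|_\omega\|y\|_2,\tag{12}$$
where $C$ depends only on $\Lambda$.

Represent $y$ by vectors $y_n$ supported on $|h|\ge r_nL_n$, where $r_n\to\infty$. Let $v$ be the part of $y_n$ in a dyadic annulus $R\le|h|<2R$, and let $v'=\sum z_{i,n}vb_{i,n}$. For $\omega$-almost all $n$, the vector $v'$ is supported in $R/2\le|h|\le4R$. With $Q=1-Q_{R/8}$, condition (5) gives
$$R\|v'\|_2^2\le C\sum_j\|Qf_jv'f_j'Q\|_{HS}^2.$$
Choose disjoint $\tilde f_j,\tilde f_j'$ equal to $1$ near the supports of $f_j,f_j'$. The supports of $z_{i,n}$ and $b_{i,n}$ have radius $o(R)$, so $Qf_jz_{i,n}=Qf_jz_{i,n}\tilde f_j$ and $b_{i,n}f_j'Q=\tilde f_j'b_{i,n}f_j'Q$. By (4), $\|\tilde f_jv\tilde f_j'\|_{HS}^2\le CR\|v\|_2^2$. This proves the estimate for each annulus. The enlarged annuli have bounded overlap, so (12) follows.

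Now let $P=N*_{\mathcal M}N$, and let $\iota$ exchange the two copies of $N$. Then $L^2(P)\ominus L^2(N)$ is obtained from $L^2(N)\otimes_{\mathcal M}(L^2(N)\ominus L^2(\mathcal M))$ by tensoring on the right. In the latter bimodule, a vector $x\otimes y$ with $x\in N\cap L^2$ has the coefficients
$$\langle E_{\mathcal M}(x^*\pi(g)x)\,y\,b_g,y\rangle=\lim_r\langle\Pi_r(x^*\pi(g)x)\,y\,b_g,y\rangle.$$
Tameness follows from (11) and (12). ∎

**Theorem 2.3.** *If $\pi(\Sigma)\subset\mathcal M$, then for every $t>0$ the operator $e^{-tD}$ on $L^2(\mathcal M)$ has a tame dilation.*

*Proof.* Consider the words of the algebraic free product of two copies of $\mathcal A$, writing letters from the second copy with a bar. We complete their spans in the projective tensor norm, separately for each number of letters and each choice of radii for the letters. Define maps $E_s$ from words to $\mathcal A$ by letting $E_0$ multiply the letters and requiring
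$$\frac d{ds}E_s(W)=E_s(\mathcal L_sW),\qquad\mathcal L_sW=-\sum_{W=A\bar yB}A\,\overline{Dy}\,B+\sum_{W=A\bar yZ\bar y'B}A\,\overline{G(y,E_s'(Z),y')}\,B.\tag{13}$$
The sums run over the barred letters of $W$ and over pairs of them. The map $E_s'$ is $E_s$ preceded by the exchange of barred and unbarred letters.

The word $Z$ and the words in the second sum have fewer letters than $W$. By induction on the number of letters, (13) is therefore a linear differential equation with bounded coefficients, and it has a unique solution. The radius of $E_s(W)$ is at most the sum of the radii of the letters of $W$. The equation can be solved separately for each $n$. Since it involves only multiplications and $D_n$, the solutions are completely bounded in each letter, uniformly in $n$, for letters of given radii.

We next show that $E_s$ is the conditional expectation of a tracial dilation. Fix $\epsilon>0$ and $J\ge1$. Put $D^\epsilon=(1-e^{-\epsilon D})/\epsilon$ and $c=1_{\mathcal M}-e^{-\epsilon D}(1_{\mathcal M})$. On $\hat{\mathcal M}=\mathcal M\oplus\mathcal M$, with the trace $\tau\oplus J\tau$, define
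$$\eta(x\oplus x')=\epsilon^{-1}\big[(e^{-\epsilon D}x+c^{1/2}x'c^{1/2})\oplus J^{-1}c^{1/2}xc^{1/2}\big].$$
By Theorem 1.3 this map is completely positive, and it is symmetric for the trace. The second summand compensates for the failure of $e^{-\epsilon D}$ to be unital. Identify $\mathcal M$ with the first summand. For $x\in\mathcal A$ we have $\eta(1)x=\epsilon^{-1}x$, and $\eta(x)-(\epsilon^{-1}x-D^\epsilon x)$ tends to zero in norm and in $L^2$ as $J\to\infty$.

Let $X_1,\dots,X_k$ be free $\hat{\mathcal M}$-valued semicircular elements with covariance $\eta$ [26]. Together with $\hat{\mathcal M}$ they generate a semifinite algebra, with a trace-preserving expectation $E$ onto $\hat{\mathcal M}$. Put $h=s/k$ and $U_l=\exp(i\sqrt hX_1)\cdots\exp(i\sqrt hX_l)$. Let $W^{[l]}$ be the value of the word $W$ when each $\bar y$ is replaced by $U_lyU_l^*$.

Expand $W^{[l+1]}$ to second order in $\sqrt hX$, where $X=X_{l+1}$. Terms linear in $X$ have expectation zero. In the quadratic terms, $XYX$ may be replaced by $\eta(E(Y))$. A double commutator therefore contributes $-hD^\epsilon y$. A pair of single commutators contributes $hG(y,E(U_l^*Z^{[l]}U_l),y')$, with $D^\epsilon$ in place of $D$. Since $U_l$ and $U_l^*$ have the same distribution over $\hat{\mathcal M}$, the inner expectation is that of $Z$ with barred and unbarred letters exchanged.

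Thus $l\mapsto E(W^{[l]})$ obeys the Euler scheme for (13) with $D^\epsilon$ in place of $D$. The error at each step is $o(h)$ in $L^2$ as $k,J\to\infty$. By induction on the number of letters, the scheme converges to the solution. Finally, $D^\epsilon\to D$ in norm on each $\mathcal A_r$ as $\epsilon\to0$.

In a tracial ultraproduct of these algebras we obtain two copies of $\mathcal M$. They generate a semifinite algebra $P_s$ and are exchanged by a trace-preserving automorphism $\iota$. The expectations onto them are given on words by $E_s$ and $E_s'$. In particular, $E_s(\bar y)=e^{-sD}y$.

It remains to prove tameness. Fix a word $A$, possibly empty, and consider the completely positive map $\Phi(x)=E_s'(A^*xA)$ on $\mathcal M$. Its adjoint $z\mapsto E_s(A\bar zA^*)$ sends each $\mathcal A_{2r}$ into some $\mathcal A_{r'}$. Hence $\Pi_r\Phi=\Pi_r\Phi\Pi_{r'}$, and this map is induced by uniformly completely bounded maps on $M$.

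By Theorem 1.3(ii) and (11), the functional $b\mapsto\sum_g\beta_y(\Phi(\pi(g))\otimes b_g)$ is bounded for $\|\cdot\|_\Sigma$. On the convolution algebra it dominates the positive functional
$$\varphi(b)=\sum_g\langle\Phi(\pi(g))\delta(y)b_g,\delta(y)\rangle.$$
Therefore $|\varphi(b)|^2\le C\varphi(b^**b)\le C\|b\|_\Sigma^2$. It follows that the bimodule $P_s\otimes_{\mathcal M}\mathcal K_\delta\otimes_{\mathcal M}P_s$ is tame. Here the tensor products are formed using $E_s'$, and the unbarred copy of $\mathcal M$ acts on the outside.

Given a word $W$, solve the backward equation $\frac d{ds}W_s=-\mathcal L_sW_s$ with $W_t=W$. Then $E_s(W_s)=E_t(W)$ for all $s\le t$. Let $\zeta_s$ be the image of $W_s$ under the linear map that sends a word to the sum of the vectors $A\otimes\delta(y)\otimes B$ over its decompositions $A\bar yB$.

For $x,b\in\mathcal A$, differentiate $\tau(E_s(W_s^*xW_s)b)$. All terms cancel except those that pair a barred letter of $W_s^*$ with one of $W_s$. These have the form
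$$\tau\big(G(y'^*,E_s'(A'^*xA),y)\,E_s'(BbB'^*)\big).$$
With $W^\circ=W-E_t(W)\in L^2(P_t)$, Theorem 1.3(i) gives
$$\langle xW^\circ b,W^\circ\rangle=2\int_0^t\langle x\zeta_sb,\zeta_s\rangle\,ds.\tag{14}$$
By normality (14) holds for all $x,b\in\mathcal M$. The vectors $W^\circ$ are total in $L^2(P_t)\ominus L^2(\mathcal M)$, so this bimodule is tame. ∎

## §3. Compressions.

In this section $\Sigma$ satisfies (2) and is a subgroup of a hyperbolic group. Since $\Sigma$ is infinite and $H^1(\Sigma,\lambda)=0$, it is nonamenable. Its tempered representations therefore have a uniform spectral gap.

The group $\Sigma$ has the rapid decay property for the ambient word length [12]. We use this in the following form: *a representation $\sigma$ that satisfies $\|\sigma(b)\|\le\|b\|_\Sigma$ for all $b\in\mathbb C\Sigma$ is tempered.* Indeed, $\|(b^**b)^{*k}\|_\Sigma$ is at most a polynomial in $k$ times $\|\lambda(b)\|^{2k}$, and we may take $2k$-th roots.

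The next proof combines the usual rescaling argument for harmonic cocycles [25] with a noncommutative form of Herz's majorization principle.

**Lemma 3.1.** *There is $\varepsilon_1>0$ with the following property. Let $\pi,\pi'$ be homomorphisms from $\Sigma$ to the unitary group of a tracial von Neumann algebra $N$, with $\operatorname{Ad}\pi$ and $\operatorname{Ad}\pi'$ tempered on $L^2(N)\ominus\mathbb C$. Suppose that the representation $\sigma(g)\xi=\pi(g)\xi\pi'(g)^*$ has an $(F,\varepsilon_1)$-invariant unit vector. Then there are a unitary $w\in N$ and a character $\chi$ such that $\pi(g)w=\chi(g)w\pi'(g)$ for all $g$.*

*Proof.* If a unit vector $\xi$ is almost invariant for $\sigma$, then $|\xi|$ is almost invariant for $\operatorname{Ad}\pi'$. Hence $|\xi|$ is close to $1$, and $\xi$ is close to a unitary. If $v,v'$ are almost invariant unitaries, then $v^*v'$ is close to a scalar. Thus, if $\sigma$ has almost invariant vectors, it fixes a unitary.

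Let $\mu$ be the minimum, over all characters $\chi$, of the bottom of the spectrum of $\sum_{s\in F}|1-\chi(s)\sigma(s)|^2$. By the preceding paragraph, it suffices to show that $\mu$ cannot be positive and arbitrarily small.

Suppose that we have examples with $0<\mu_k\to0$. Absorb the minimizing character into $\pi_k'$, and choose unit vectors $\xi_k$ with spectral support in $[\mu_k,(1+1/k)\mu_k]$. After conjugating $\pi_k'$, we may assume that $\|\xi_k-1\|_2\to0$. Then $\|\pi_k(g)-\pi_k'(g)\|_2\to0$ for every $g$. In the ultraproduct of the Hilbert spaces, the cocycle
$$b(g)=\big(\mu_k^{-1/2}(\sigma_k(g)\xi_k-\xi_k)\big)_k$$
satisfies $\sum_{s\in F}\|b(s)\|^2=1$ and $\sum_{s\in F}b(s)=0$. It is therefore not a coboundary.

The function $\gamma(g)=\langle b(g),1\rangle$ is a homomorphism into $i\mathbb R$. Twisting $\sigma_k$ by the character $\exp(-\sqrt{\mu_k}\,\gamma)$ replaces $b$ by $b-\gamma1$. By the minimality of $\mu_k$ we get $\gamma=0$. To contradict (2), it remains to show that the limit representation is tempered on $1^\perp$.

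On the closure of the bounded sequences it agrees with the ultraproduct of the representations $\operatorname{Ad}\pi_k$, which is tempered on $1^\perp$. If $\eta$ is orthogonal to all bounded sequences, then $|\eta|$ and $|\eta^*|$ are orthogonal to $1$. Write $\eta=|\eta^*|^{1/2}u|\eta|^{1/2}$ with $u$ unitary. The Cauchy–Schwarz inequality gives
$$|\langle\sigma(g)\eta,\eta\rangle|^2\le\langle\operatorname{Ad}\pi(g)|\eta^*|,|\eta^*|\rangle\,\langle\operatorname{Ad}\pi'(g)|\eta|,|\eta|\rangle.$$
Both factors on the right are nonnegative tempered coefficients. Hence $|\langle\sigma(a)\eta,\eta\rangle|\le\|a\|_\Sigma\|\eta\|^2$ for $a\in\mathbb C\Sigma$, and this part of the representation is tempered too. ∎

We return to the setting of §2. For a finitely supported symmetric probability measure $\nu$ on $\Sigma$, write $\mathbb E_\nu$ for the average over $g$, and put $\rho(\nu)=\|\lambda(\nu)\|$. By nonamenability, $\rho(\nu)$ can be made arbitrarily small.

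**Lemma 3.2.** *There are constants $\varepsilon_0>0$ and $C$, depending only on $(\Sigma,F)$, with the following property. Let $(P,\iota)$ be a tame dilation of $\phi$ on $L^2(N)$, and suppose that $\|\pi(s)-\iota\pi(s)\|_2\le\varepsilon\le\varepsilon_0$ for $s\in F$.*

(i) *There is $w\in P$ such that $ww^*=p$, $w^*w=\iota(p)$ and $\pi(g)w=w\,\iota\pi(g)$ for all $g$. Moreover, $\langle\phi\pi(g),\pi(g)\rangle\ge1-C\varepsilon$ for all $g$.*

(ii) *For a suitable choice of $w$, the map $S(a)=E_N(w\,\iota(a))$ is a nonzero positive contraction on $pL^2(N)$. For every $k\ge0$,*
$$\mathbb E_\nu\big\langle\phi^k(b^*\pi(g)a),\,b^*\pi(g)a\big\rangle\longrightarrow\langle S^ka,a\rangle\langle S^kb,b\rangle\qquad\text{as }\rho(\nu)\to0,\tag{15}$$
*uniformly for $a,b\in pN$ in any set that is bounded in norm and in $L^2$.*

*Proof.* Apply (10) with $b_g$ a scalar multiple of $\pi(g)^*$. This shows that $\operatorname{Ad}\pi$ is tempered on $L^2(pPp)\ominus\mathbb Cp$. Applying $\iota$ gives the corresponding statement for $\iota\pi$. In particular, $pPp$ and $\iota(p)P\iota(p)$ are factors. Since $p$ and $\iota(p)$ have the same trace and are not orthogonal, they are equivalent.

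Lemma 3.1 now applies to $pL^2(P)\iota(p)$, with the almost invariant vector $\xi=p\,\iota(p)$. It gives $w$ and $\chi$. The representation is tempered on $w^\perp$, so $\xi$ lies within $C\varepsilon$ of $\mathbb Cw$. Therefore
$$0\le\langle\pi(g),\phi\pi(g)\rangle=\langle\pi(g)\,\xi\,\iota\pi(g)^*,\xi\rangle=\chi(g)+O(\varepsilon),$$
uniformly in $g$. For small $\varepsilon_0$ this forces $\chi=1$, which proves (i).

For (ii), write $w\,\iota(a)=S(a)+a^\circ$. Then
$$\phi(b^*\pi(g)a)=S(b)^*\pi(g)S(a)+z_g,\qquad z_g=E_N(b^{\circ*}\pi(g)a^\circ).$$
The elements $z_g$ are uniformly bounded in norm. By tameness,
$$\mathbb E_\nu\|z_g\|_2^2=\big\langle\mathbb E_\nu\,\pi(g)a^\circ z_g^*,\,b^\circ\big\rangle=O(\rho(\nu)).$$
Since $S$ is contractive both in norm and in $L^2$, we may iterate this. Thus $\phi^k(b^*\pi(g)a)-S^k(b)^*\pi(g)S^k(a)$ tends to zero in mean square.

For $x\in L^2(pNp)$ we have $\|\mathbb E_\nu\pi(g)x\pi(g)^*-\tau(x)p\|_2\le\rho(\nu)\|x\|_2$. The left side of (15) therefore tends to $\langle S^ka,a\rangle\overline{\langle S^kb,b\rangle}$. Since $\phi\ge0$, the nonzero numbers $\langle Sa,a\rangle$ all have the same argument. Multiplying $w$ by a scalar makes $S$ positive. Taking $a=b=p$ and using (i) shows that $S\ne0$. ∎

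**Lemma 3.3.** *Suppose that $\pi(\Sigma)\subset\mathcal M$. Let $t>0$ be so small that Lemma 3.2 applies to the dilation of $\phi=e^{-tD}$. Then $\|S\|=1$.*

*Proof.* Suppose instead that $\|S\|^2=e^{-t\ell}$ with $\ell>0$. For $r<\ell$ we have $1_{[0,r]}(D)\le e^{ktr}\phi^k$. Taking $k$ large in (15), we get
$$\mathbb E_\nu\big\|1_{[0,r]}(D)\,b^*\pi(g)a\big\|_2^2\to0\qquad\text{as }\rho(\nu)\to0,\tag{16}$$
with the same uniformity as in (15). We will improve on (16) by cutting words in two and absorbing one piece into $b$.

Fix $a\in p\mathcal M\cap L^2$, put $r=3\ell/4$, and let $Q=Q_{rL_n}$. Fix also a unitary from $\mathcal H$ onto $\ell^2$. Through it, a Hilbert–Schmidt operator $\kappa$ on $\mathcal H$ becomes the row at $e$ of a unique element $\kappa^\sharp\in L^2(M)$. The map $\kappa\mapsto\kappa^\sharp$ is an isometry of right $M$-modules, and $(\kappa Q_R)^\sharp$ is the part of $\kappa^\sharp$ in the ball of radius $R$.

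Let $f,q$ be disjoint and let $\eta>0$. We claim that there is $K$ such that, for every $g\in\Sigma$, the sequence
$$L_n^{-1/2}\big(Qf\,a_n^*\pi_n(g)\,q\big)^\sharp p_n$$
lies within $\eta$ of some $b^*$, where $b\in p\mathcal M$ and $\|b\|,\|b\|_2\le K$. The distance is taken in the ultraproduct of the spaces $L^2(M,\operatorname{Tr}/t_n)$.

Apply Lemma 3.2(i) to $e^{-sD}$ and let $s\to0$. This shows that $\Pi_R\pi(g)\to\pi(g)$ in $L^2$, uniformly in $g$. By the second estimate in (4), we may therefore replace $a^*\pi(g)$ by some $x\in\mathcal A_R$. Here $R\ge1$ and the norm of $x$ in $\mathcal A_R$ are bounded independently of $g$. We omit the index $n$ and put $\kappa=Qfxq$ and $Q'=Q_{(r+R)L_n}$, so that $Qx=QxQ'$.

Choose $\tilde q$ disjoint from $f$ and equal to $1$ near $\operatorname{supp}q$. For every projection $z\in M$,
$$\kappa z=(Qfx\tilde q)\,Q'[q,z]+Qf(xz)q-Qfx\,Q'(1-\tilde q)zq.$$
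By (4), the last two terms have Hilbert–Schmidt norm at most $C(L_n\operatorname{Tr}z)^{1/2}$.

For the first term, take a standard partition of unity $(\psi_i)$ of $[0,1]$ with mesh $\theta$, and put $\chi_i=\psi_i\circ q$. The sum of the terms $\chi_i[q,z]\chi_j$ with $|i-j|\le2$ has norm at most $C\theta$. In the remaining terms $\chi_i$ and $\chi_j$ are disjoint, so (4) applies to them. Altogether,
$$\|\kappa z\|_{HS}\le C\theta\,(t_nL_n)^{1/2}+C_\theta(L_n\operatorname{Tr}z)^{1/2}.\tag{17}$$

Put $v=L_n^{-1/2}\kappa^\sharp$, and let $z$ be the spectral projection of $|v|$ for $(K',\infty)$. Then $\operatorname{Tr}z\le Ct_n/K'^2$. By (17), if $\theta$ is small and $K'$ is then large, $vz$ is as small as we like. Since $\Pi_{r+R}v=v$, the element $b^*=\Pi_{r+R}(v(1-z))\,p$ proves the claim.

Now let $g_1,g_2$ be independent with law $\nu$, and put $x=a^*\pi(g_1)$ and $y=\pi(g_2)a$. We have
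$$Qf_j\,xy\,f_j'Q=\big(Qf_jx(1-q_j)\big)\,yf_j'Q+Qf_jx\,\big(q_jyf_j'Q\big).$$
Measure these operators by the Hilbert–Schmidt norm divided by $(t_nL_n)^{1/2}$. By the claim and (16), the mean square over $g_2$ of the first term tends to zero as $\rho(\nu)\to0$, uniformly in $g_1$. Taking adjoints gives the same for the second term, with $g_1$ and $g_2$ exchanged.

If $\frac12\ell L_n\le|h|\le\frac54\ell L_n$, then at least $\frac14\ell L_n-C$ points of $[h,e]$ lie within $rL_n$ of both ends. By (5), the average under $\nu*\nu$ of the mass of $a^*\pi(g)a$ in this range of lengths tends to zero. Combining this with (16), we get
$$\mathbb E_{\nu*\nu}\big\|1_{[0,6\ell/5]}(D)\,a^*\pi(g)a\big\|_2^2\to0.$$
Now (15) for $k=0,1$ gives $\langle Sa,a\rangle^2\le e^{-6t\ell/5}\|a\|_2^4$. Since $a$ was arbitrary and $S\ge0$, this contradicts $\|S\|^2=e^{-t\ell}$. ∎

**Theorem 3.4.** *Let $\Lambda$ be an i.c.c. hyperbolic group. Let $\Sigma$ be an infinite, finitely generated subgroup of a hyperbolic group, and suppose that $\Sigma$ satisfies (2). For every $\varepsilon>0$ there is $L$ such that every admissible homomorphism $\pi:\Sigma\to\mathcal U(pMp)$ has a conjugate satisfying (3).*

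*Proof.* We may assume that $\varepsilon$ is small. Let $L(\pi)$ be the least positive integer $L$ for which some conjugate of $\pi$ satisfies (3). Suppose that $L_n=L(\pi_n)\to\infty$, where $\pi_n$ itself satisfies (3) with $L=L_n$. Form $\mathcal M\subset\mathcal N$ and $\pi$ as in §2. Then $\|\pi(s)-E_{\mathcal M}\pi(s)\|_2\le\varepsilon$ for $s\in F$.

We will conjugate $\pi$ by rows $V$ over $\mathcal N$ with $VV^*=p$. Absorbing the extra indices into $B(\ell^2)$ does not affect word length, and $V$ lifts to partial isometries $V_n$ with $V_nV_n^*=p_n$. Each such conjugation therefore replaces the $\pi_n$ by conjugates.

The same absorption shows that $\tau(1_{\mathcal M})=\infty$. Since $\mathcal N$ is a factor and $\|p-1_{\mathcal M}p\|_2\le\varepsilon$, a conjugation within $C\varepsilon$ of $p$ moves $p$ under $1_{\mathcal M}$. For small $\varepsilon$, Lemma 3.2 then applies to the dilation of $\phi=E_{\mathcal M}$ from Lemma 2.2.

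Since $\phi^2=\phi$, (15) shows that $S$ is a nonzero projection. Choose a nonzero bounded $a$ in its range. Then $w\,\iota(a)=a$, because $w\,\iota(a)$ and its expectation $S(a)=a$ have the same $L^2$ norm.

Form the row $A=(c_g\pi(g)a)_{g\in\Sigma}$, with positive square-summable coefficients $c_g$. It satisfies $w\,\iota(A)=A$. Its left support commutes with $\pi(\Sigma)$, and so equals $p$. The polar part $V$ of $A$ thus satisfies $VV^*=p$ and $w\,\iota(V)=V$. Hence $V^*\pi(g)V$ is fixed by $\iota$, which means that its entries lie in $\mathcal M$. We may therefore assume that $\pi(\Sigma)\subset\mathcal M$.

Now fix $t$ as in Lemma 3.3, and let $\iota,w,S$ refer to the dilation of $e^{-tD}$. Let $\eta>0$. Since $S\ge0$ and $\|S\|=1$, there is a bounded $a\in p\mathcal M$ with $\|a\|_2=1$ and $\|w\,\iota(a)-a\|_2\le\eta$.

The finite row $A=(\nu(g)^{1/2}\pi(g)a)_g$ satisfies $\|w\,\iota(A)-A\|_2\le\eta$. If $\rho(\nu)$ is small enough, it also satisfies $\|AA^*-p\|_2\le\eta$. Let $V_0$ be the polar part of $A$, and let $V$ be the longer row $(V_0,\ p-V_0V_0^*)$. Then $VV^*=p$ and $\|w\,\iota(V)-V\|_2\le C\eta$. For $y=V^*\pi(s)V$ we obtain
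$$2\langle(1-e^{-tD})y,y\rangle=\|\iota(y)-y\|_2^2\le C\eta^2.$$
Since $t$ is fixed and $\eta$ is arbitrary, we can make $\|1_{[1/3,\infty)}(D)y\|_2$ as small as we like for all $s\in F$. For $\omega$-almost all $n$, some conjugate of $\pi_n$ then satisfies (3) with $L=\lceil L_n/2\rceil$. This contradicts the definition of $L_n$. ∎

**Corollary 3.5.** *Let $\Gamma$ be a torsion-free hyperbolic group that has an infinite, finitely generated subgroup $\Sigma$ satisfying (2). Then*
$$\mathcal F(L(\Gamma))=\{1\}.$$

*Proof.* The group $\Gamma$ is nonamenable, hence i.c.c. Apply Theorem 3.4 with $\Lambda=\Gamma$ and $\varepsilon^2=1/2$. Let $B$ be the number of elements in the resulting ball of radius $L$.

Let $t\in\mathcal F(L(\Gamma))$, and take an isomorphism of $L(\Gamma)$ onto $pMp$, where $\operatorname{Tr}(p)=t$. Its restriction $\pi$ to $\Sigma$ is tempered. The representation $\operatorname{Ad}\pi$ on $L^2(pMp)\ominus\mathbb Cp$ is the conjugation representation on $\ell^2(\Gamma\setminus\{e\})$. This is tempered, because centralizers of nontrivial elements of $\Gamma$ are cyclic. Thus $\pi$ is admissible.

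After a conjugation, (3) holds, and we apply it to $\pi(e)=p$. Every Fourier coefficient $p_h$ has trace-class norm at most $\operatorname{Tr}(p)$. Hence
$$\frac t2\le\sum_{|h|\le L}\|p_h\|_{HS}^2\le Bt^2.$$
The subgroup $\mathcal F(L(\Gamma))$ of $\mathbb R_+^*$ is therefore bounded below by $1/(2B)$, and so it is trivial. ∎

## §4. Random groups.

Fix $m\ge2$ and put $q=2m-1$. A random group at density $d$ has $m$ generators and $\lfloor q^{d\ell}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length $\ell$. Statements about it are understood to hold with probability tending to $1$ as $\ell\to\infty$.

For $d<1/2$ the group is torsion-free, hyperbolic and nonelementary, by Gromov's theorem; see [16], [17]. For $d<1/5$ its presentation satisfies Dehn's algorithm [16]. That is, every nonempty reduced word representing $e$ contains more than half of a cyclic conjugate of a relator or of its inverse.

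**Theorem 4.1.** *A random group at density $0<d<1/5$ satisfies (2).*

*Proof.* Let $\sigma$ be tempered. By nonamenability, each class in $H^1$ has a representative $b$ with $\sum_sb(s)=0$, where $s$ runs over the generators and their inverses. Suppose that $b\ne0$, and normalize it so that the mean of $\|b(s)\|^2$ is $1$. Then $\|b(w)\|\le C|w|$ for every word $w$. This makes the error terms below uniform in $\sigma$ and $b$.

For a uniformly random reduced word $w=s_1\cdots s_k$, write $b(w)=\sum_iX_i$ with $X_i=\sigma(s_1\cdots s_{i-1})b(s_i)$. The conditional mean of $X_{i+1}$ given $s_1,\dots,s_i$ is $X_i/q$. Hence
$$\mathbb E\langle X_i,X_j\rangle=q^{-|i-j|},\qquad k\le\mathbb E\|b(w)\|^2\le2k.\tag{18}$$

Fix an integer $K>2/d$. Cut each relator $r$ into $K$ blocks $w_1,\dots,w_K$ of nearly equal length. Then
$$0=b(r)=\sum_iY_i,\qquad Y_i=\sigma(w_1\cdots w_{i-1})b(w_i).$$
We average $\|\sum_iY_i\|^2$ over the relators. The empirical distribution of any two cyclically adjacent blocks is exponentially close to the uniform distribution on reduced words. By (18), the diagonal terms therefore contribute at least $\ell-o(1)$, and the adjacent terms at least $-o(1)$.

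For two nonadjacent blocks, number them so that the shorter arc $v$ between them runs from $w_i$ to $w_j$. Up to a bounded error, $\ell/K\le|v|\le\ell/2-\ell/K$. Since $r=e$ in the group,
$$\langle Y_i,Y_j\rangle=-\langle b(w_i^{-1}),\sigma(v)b(w_j)\rangle.$$
Put $N=100K^2$, and condition on the blocks $w_i,w_j$ of all the relators. All but an exponentially small proportion of the relators can be divided into $N$-tuples $r_1,\dots,r_N$ that share these two blocks.

We claim that the arcs $v_1,\dots,v_N$ of a given tuple freely generate a free subgroup, except with exponentially small probability. Put $\eta=1/(10K)$. Outside an event of exponentially small probability, each subword of length $\lceil\eta\ell\rceil$ of some $v_a^{\pm1}$ occurs in the cyclic words $r_1^{\pm1},\dots,r_N^{\pm1}$ only in its own position. In a reduced product of the $v_a^{\pm1}$, consecutive factors then cancel in fewer than $\eta\ell$ letters.

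A subword of length $\lceil\ell/2\rceil$ of such a product contains a junction of two factors, with at least $\eta\ell$ letters on each side. It therefore cannot occur in any $r_a^{\pm1}$. There are $O(\ell)$ such subwords. The probability that one of them occurs in another relator is at most $\ell^{O(1)}q^{(d+2/K-1/2)\ell}$, which is exponentially small. Dehn's algorithm now proves the claim.

By Markov's inequality, all but an exponentially small proportion of the tuples are free. For a free tuple, $\|\frac1N\sum_a\sigma(v_a)\|\le2/\sqrt N$, since $\sigma$ is tempered. By (18) and the Cauchy–Schwarz inequality, the nonadjacent terms contribute in absolute value at most
$$K^2\cdot\frac2{\sqrt N}\cdot\frac{2\ell}K+O(1)=\frac{2\ell}5+O(1).$$
Thus $0\ge3\ell/5-O(1)$, which is impossible for large $\ell$. ∎

**Corollary 4.2.** *Let $\Gamma$ be a random group at density $0<d<1/5$. Then the factors $L(\Gamma)_t$, $t>0$, are pairwise nonisomorphic. In particular, none of them is a free group factor.*

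*Proof.* Combine Theorem 4.1 with Corollary 3.5. The last assertion follows from [18]. ∎
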